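# An Unconditional Barrier for Dynamic Cell-Probe Lower Bounds

Claude

*Autonomous unpublished manuscript*

## Abstract

The strongest known update/query trade-off for an explicit dynamic problem is $t_q=\Omega\big((\log n/\log(t_uw))^2\big)$. Ko recently proved it for multiphase Disjointness and directed reachability. We show that it is the exact limit of polynomial-degree Sum-of-Squares proofs for every update time $\log^7n\le t_u\le n$. The Disjointness bound has a proof of degree $n^3$. For every dynamic problem and every constant $c$, no proof of degree $n^c$ improves the trade-off by more than a constant factor.

Any polynomial lower bound, including the cell-probe form of Pătraşcu's Multiphase Conjecture, requires degree $2^{n^{\Omega(1)}}$. The barrier extends to Pătraşcu's communication game and to the static cell-sampling bound. Unlike the natural-proofs barrier for data structures, it uses no cryptographic assumption and applies to proofs tailored to a single problem.

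Our main tool is an expanding system of linear equations, indexed by all update histories, that a data structure can evaluate with few probes.

## 1 Introduction

Ko's verification framework has brought Boolean dynamic lower bounds to the scale $(\log n/\log\log n)^2$ [Ko26a, Ko26b]. Larsen reached the same scale for word-size answers in 2012 [Lar12a], and no explicit problem is known to be harder. Yet Pătraşcu conjectured that multiphase Disjointness, and hence dynamic reachability, needs polynomial time [Păt10]. Could a better hard problem, input distribution or communication game take present methods further?

We answer this question for a broad class of arguments. A cell-probe data structure is described by a finite table, its *program*. Correctness is a system of polynomial equations in the bits of the program, and a lower bound says that this system has no solution. We study Sum-of-Squares (SoS) refutations of the system.

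A proof of polynomial degree may reason in any way about polynomially many complete executions. It may also sum over exponentially many inputs or messages, and apply Cauchy–Schwarz and moment inequalities. Its length is unrestricted. We show that this suffices for the Chronogram method, cell sampling and Ko's verification step, as combined in the Disjointness bound. We then show that no such proof gives a better trade-off for any problem.

**Scope.** We do not prove or refute the Multiphase Conjecture, and we give no higher lower bound. Our result concerns proofs. It does not restrict arguments outside low-degree SoS, such as counting all programs or Gaussian elimination over $\mathbb F_2$. It is tight for the trade-off when $t_u\ge\log^7n$. For the single quantity $\max(t_u,t_q)$, it places the limit between $(\log n/\log\log n)^2$ and $O(\log^6n)$.

### 1.1 Previous work

#### 1.1.1 Lower bounds and barriers

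The Chronogram method of Fredman and Saks [FS89] gives $\Omega(\log n/\log\log n)$, and Pătraşcu and Demaine [PD06] reached $\Omega(\log n)$. Larsen [Lar12a] combined the Chronogram with cell sampling [Sie04, PTW10] to obtain the quadratic trade-off. For Boolean problems, Larsen, Weinstein and Yu [LWY20] proved $\widetilde\Omega(\log^{3/2}n)$. Ko closed the gap for Inner Product and Disjointness [Ko26a, Ko26b]. He then treated amortization and bounded error [Ko26c], sparse sets [Ko26d] and range parity [Ko26e].

Ko [Ko26a] argues that the Chronogram method cannot go much further without better static bounds. Sufficiently strong static bounds would imply new results on rigidity or circuits [DGW19, Vio19]. Korten, Pitassi and Impagliazzo [KPI25] relate static bounds to local pseudorandom generators.

The closest barrier is that of Koucký, Loff, Molli and Saks [KLMS26]. They show that natural proofs cannot pass the $\log^2n$ scale if certain locally updatable pseudorandom functions exist. Their barrier is conditional, and it concerns arguments that also apply to random problems. Ours is unconditional and concerns a different class of arguments.

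#### 1.1.2 Proof complexity of lower bounds

Planting a generator inside a circuit to make circuit lower bounds hard to prove goes back to [ABRW04, Kra04]. Austrin and Risse [AR23] used this idea to show that SoS needs degree $s^{1-\varepsilon}$ to rule out circuits of size $s$, for every function and all $s$ above a polynomial. Dvořák, Loff and Sherif [DLS24] study related relaxations of communication protocols.

Like [AR23], we plant an expanding XOR system and apply the theorem of Grigoriev and Schoenebeck [Gri01, Sch08]. Two difficulties are new. A query reads only a tiny part of its input, and the degree must exceed the length of an entire execution.

### 1.2 Our results

**Main result: the limit of polynomial-degree proofs.** A problem has *size* $n$ if it has at most $n$ possible updates and $n$ possible queries, and its histories have length at most $n$. The word size is $w=\Theta(\log n)$.

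**Theorem 1.1 (informal).** *Let $f$ be any dynamic problem of size $n$.*

*(a) For every constant $c$ and every $\log^7n\le t_u\le n$, no SoS proof of degree $n^c$ rules out a data structure for $f$ with update time $t_u$ and query time*
$$t_q=C_c\left(\frac{\log n}{\log(t_uw)}\right)^2,$$
*where $C_c$ is a constant independent of $f$.*

*(b) There is a constant $C$ such that, for $C\log^6n\le t\le n$, every SoS proof of $\max(t_u,t_q)>t$ has degree $2^{\Omega(t^{1/3}/\log n)}$.*

Theorem 3.1 is the formal statement. It concerns deterministic worst-case data structures, against which lower bounds are easiest to prove. Part (a) is tight.

**Theorem 1.2 (informal).** *The bound $t_q=\Omega\big((\log n/\log(t_uw))^2\big)$ for multiphase Disjointness with $n$ sets has an SoS proof of degree $n^3$. The same proof applies to incremental directed reachability.*

The lower bound itself is Ko's [Ko26b]; the bound on the degree is new. Thus, as far as polynomial-degree SoS can certify in this range of update times, no dynamic problem is harder than Disjointness.

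**Corollary I: the multiphase game.** Pătraşcu proposed to prove his conjecture through a three-party communication game. Ruling out protocols with $n^{1+\delta}$ bits of advice and $n^\delta$ bits of communication requires degree $2^{n^{\Omega(1)}}$, for every fixed $\delta\in(0,1)$ (Corollary A.1).

**Corollary II: static problems.** For inputs of $k$ words and space $s\ge k\log^2n$, polynomial-degree proofs cannot give a query bound above $O(\log n/\log(s/k))$ (Corollary A.2). This is the order of the cell-sampling bound [Sie04, Lar12b].

### 1.3 Proof overview

We construct a *pseudo-data-structure*: an object that behaves like a distribution over correct programs under all low-degree tests.

Suppose that the program contains a large table, and that each answer is the XOR of a few table entries. If the sets of entries used by different inputs expand, then SoS cannot refute any assignment of answers. But a query learns only polylogarithmically many bits about the history. Exponentially many histories must therefore use the same entries, and expansion fails.

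#### 1.3.1 The outer layer: a tree of checkpoints

We attach variables, called a *pad*, to checkpoints of the history whose ages grow by a factor $\beta=t_u^{\Theta(1)}$. Over all histories, the checkpoints form a tree of depth $\ell\approx\log n/\log\beta$.

A query climbs this tree carrying a label of $O(\log n)$ bits. At each node it XORs in $d=O(\ell)$ pad entries selected by its label, as in Siegel's hashing [Sie04]. It then hashes its label with $d$ entries of the node's *key*, a table that describes the updates since the parent checkpoint. The cost is $O(\ell^2)$.

#### 1.3.2 The inner layer: light and heavy nodes

Consider the XOR of many such queries. At a node visited by few of them, many pad variables survive. Nodes visited by many queries are rare, so the subtree they form has a short description. A suitable hash function has few collisions on every set with a short description. Hence few queries cancel before reaching a lightly visited node, and the XOR contains many variables. The aim is similar to that of Maurer and Tessaro [MT07], who use expanders to extend the domain of a random function.

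#### 1.3.3 The complete argument

The updates must still compute the pads and keys. They do so by asking the data structure itself. We add auxiliary queries whose prescribed answers are the entries of future pads and keys. The system tolerates arbitrary right-hand sides, so the keys may be arbitrary functions of the updates. Feeding outputs back in this way resembles Krajíček's iteration of generators [Kra04]. The work is spread over time as in [OvL81].

**Organization.** Section 2 defines the model and the proof system. Section 3 proves the barrier, using an expansion bound proved in Section 4. Section 5 proves Theorem 1.2. Appendix A derives the corollaries.

## 2 Preliminaries

Logarithms are binary, and $n$ is sufficiently large.

### 2.1 Cell-probe conventions

A *dynamic problem of size $n$* consists of sets $\mathcal U$ of updates and $\mathcal Q$ of queries, each of size at most $n$, and a function $f:\mathcal U^{\le n}\times\mathcal Q\to[n]$. If some histories are illegal, extend $f$ to them arbitrarily. We write $h_{\le c}$ for the first $c$ updates of a history $h$; it is empty if $c\le0$.

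Cells and addresses have $w$ bits, where $3\log n\le w=O(\log n)$. Memory starts at zero. An update makes $t_u$ probes, each of which reads a cell and may overwrite it. A query reads $t_q$ cells and returns an answer.

A *program* contains one instruction for each operation and each list of words that this operation may have read so far. An instruction has $2w+1$ bits: an address, a write flag and a word. Queries ignore the flag, and the word in a query's last instruction is its answer. For fixed $t_u$ and $t_q$, the programs are thus the points $\pi$ of a Boolean cube.

Let $\mathrm{Err}_{h,q}(\pi)$ be $1$ if $\pi$ answers $q$ incorrectly after history $h$, and $0$ otherwise. This function has a decision tree of depth $(nt_u+t_q+1)(2w+1)$, so its degree is at most that number.

### 2.2 Sum-of-Squares

We identify functions on a cube with multilinear real polynomials. Degree parameters $D$ are rounded down to even integers.

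**Definition 2.1.** A *degree-$D$ proof* ruling out times $(t_u,t_q)$ is an identity on the cube
$$-1=\sum_i p_i^2+\sum_{h,q}r_{h,q}\,\mathrm{Err}_{h,q},$$
in which every $p_i$, $r_{h,q}$ and $\mathrm{Err}_{h,q}$ used has degree at most $D/2$.

A *degree-$D$ pseudo-expectation* is a linear functional $\widetilde{\mathbb E}$ on polynomials of degree at most $D$ such that $\widetilde{\mathbb E}\,1=1$ and $\widetilde{\mathbb E}\,p^2\ge0$ whenever $\deg p\le D/2$. It is a *pseudo-data-structure* if also $\widetilde{\mathbb E}\,\mathrm{Err}_{h,q}=0$ for every $\mathrm{Err}_{h,q}$ of degree at most $D/2$.

The next two facts are standard.

**Fact 2.2 (Duality).** *A degree-$D$ proof exists if and only if no degree-$D$ pseudo-data-structure exists.*

*Proof.* For a pseudo-data-structure, Cauchy–Schwarz and $\mathrm{Err}^2=\mathrm{Err}$ give $\widetilde{\mathbb E}[r\,\mathrm{Err}]=0$. Applying $\widetilde{\mathbb E}$ to a proof would then give $-1\ge0$.

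Conversely, the possible right-hand sides form a convex cone. If it omits $-1$, some nonzero functional $\Lambda$ is nonnegative on it. Every character $\chi$ of degree at most $D$ is a product $\chi_1\chi_2$ of characters of degree at most $D/2$, and $1\pm\chi=(\chi_1\pm\chi_2)^2/2$. Hence $|\Lambda\chi|\le\Lambda1$, so $\Lambda1>0$. Then $\Lambda/\Lambda1$ is a pseudo-data-structure. ∎

**Fact 2.3.** *Let $\widetilde{\mathbb E}$ have degree $D$.*

*(a) If $g\ge0$ has a decision tree of depth at most $D/2$, then $\widetilde{\mathbb E}\,g\ge0$.*

*(b) If $r$ is a power of two and $r\deg p\le D$, then $\widetilde{\mathbb E}\,p^r\ge(\widetilde{\mathbb E}\,p)^r$.*

*(c) If each bit of $\pi(z)$ has a decision tree of depth $\delta$ in $z$, then $p\mapsto\widetilde{\mathbb E}\,p(\pi(z))$ is a pseudo-expectation of degree $D/\delta$.*

*Proof.* For (a), $\sqrt g$ has the same tree as $g$. For (b), iterate $\widetilde{\mathbb E}(p-\widetilde{\mathbb E}p)^2\ge0$. For (c), substitution preserves squares and multiplies degrees by at most $\delta$. ∎

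For example, (a) covers encoding arguments in which the encoder and the decoder each inspect at most $D/4$ program bits. Under $\widetilde{\mathbb E}$, the term $\mathbf 1[\mathrm{Enc}(x)=\mu]\,\mathbf 1[\mathrm{Dec}(\mu)=x]$ is at most $\mathbf 1[\mathrm{Dec}(\mu)=x]$. Summing over $x$ and $\mu$ bounds the number of decoded inputs by the number of messages.

**Lemma 2.4 (Grigoriev; Schoenebeck).** *Let $4\mid L$. Consider linear equations over $\mathbb F_2$ such that the left sides of any $x\le L$ of them sum to a form with at least $x$ variables. Then some pseudo-expectation of degree $L/2$ gives value $0$ to the violation indicator of every equation with at most $L/2$ variables.*

*Proof.* Call a set $S$ of at most $L/2$ variables *derivable* if it is the support of the sum of a set $J$ of at most $L$ equations. Then $|J|\le L/2$. Moreover $J$ is unique, since the symmetric difference of two choices has size at most $L$ and empty support.

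Let $\sigma(S)=\pm1$ according as the right sides in $J$ sum to $0$ or $1$. Let $\sigma(S)=0$ if $S$ is not derivable. Define $\widetilde{\mathbb E}\,\chi_S=\sigma(S)$, where $\chi_S(z)=(-1)^{\sum_{i\in S}z_i}$. This gives the violation indicators value $0$.

For sets of size at most $L/4$, write $S\sim S'$ if $S\triangle S'$ is derivable. Taking symmetric differences of derivations shows that this is an equivalence relation. It also shows that $\sigma(S\triangle S')=\sigma(S\triangle S_0)\sigma(S'\triangle S_0)$ within the class of $S_0$. Summing over class representatives,
$$\widetilde{\mathbb E}\,p^2=\sum_{S_0}\Big(\sum_{S\sim S_0}\hat p(S)\,\sigma(S\triangle S_0)\Big)^2\ge0.\qquad∎$$

## 3 Main proof

**Theorem 3.1 (Main theorem).** *There is an absolute constant $C$ with the following property. Let $\theta\ge1$ and $\beta\ge256$ be integers, and let $\ell$ be the least integer with $\beta^\ell>n$. Suppose that*
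$$C\beta^2\theta^3\ell^6\le t_u\le n,\qquad C\theta^2\ell^2\le t_q\le n.$$
*Then every dynamic problem of size $n$ has a pseudo-data-structure of degree $n^\theta$ with times $(t_u,t_q)$.*

By Fact 2.2, this implies Theorem 1.1.

- For (a), take $\theta=\lceil c\rceil$ and $\beta=\lfloor t_u^{1/15}\rfloor$. Then $\beta^2\ell^6\le t_u^{2/15+6/7}=o(t_u)$ and $\ell=O(\log n/\log(t_uw))$.
- For (b), take $\beta=256$ and $\theta=\Theta\big((t/\log^6n)^{1/3}\big)$.

**Parameters.** Let $L$ be the least power of two that is at least $n^{8\theta}$. Put
$$W=7\log L,\qquad \Sigma=\{0,1\}^W,\qquad d=\left\lceil\frac{8\log(4|\Sigma|)}{\log\beta}\right\rceil.$$
Elements of $\Sigma$ are *symbols*, and a symbol occupies $O(\theta)$ cells. Since $\beta\le n$, we have $16\le d=O(\theta\log n/\log\beta)$.

### 3.1 Linear forms on a tree

Consider any rooted tree with leaves at level $0$ and root at level $\ell$, where $1\le\ell\le\log n$. For $j<\ell$, let each level-$j$ node $v$ have a *name* $y(v)$ in a set $\mathcal Y_j$. Assume that siblings have different names, and that $|\mathcal Y_j|\le n^{b_j}$ for integers $1\le b_j\le3n^2$. Define
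$$\kappa_j=12\ell^2b_j\quad(j<\ell),\qquad\kappa_\ell=L,\qquad s_j=d\beta\kappa_j.$$
For $j<\ell$ we have $s_j\le36d\ell^2n^3\le\sqrt L$.

A level-$j$ node $v$ owns symbol-valued variables $P[v,e]$ for $e\in[s_j]$, which form its *pad*. The construction uses three families of fixed functions:

- $\Gamma_j$ assigns a $d$-subset of $[s_j]$ to each symbol, for $j\le\ell$;
- $K_j:\mathcal Y_j\times[s_j]\to\Sigma$ gives the *keys*, for $j<\ell$;
- $\rho_j:\Sigma^{d+1}\to\Sigma$ is a hash function, for $j<\ell$.

A *state* is a pair $(v,\lambda)$ of a node and a symbol, called its *label*. Define
$$\mathrm{view}_j(y,\lambda)=\big(\lambda,\ (K_j(y,e))_{e\in\Gamma_j(\lambda)}\big).$$
A leaf state $(v_0,\lambda_0)$ generates a *trajectory* $(v_j,\lambda_j)_{0\le j\le\ell}$. Here $v_{j+1}$ is the parent of $v_j$, and
$$\lambda_{j+1}=\rho_j\big(\mathrm{view}_j(y(v_j),\lambda_j)\big).$$
The trajectory does not depend on the pads. It defines the linear form
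$$F(v_0,\lambda_0)=\bigoplus_{j=0}^{\ell}\ \bigoplus_{e\in\Gamma_j(\lambda_j)}P[v_j,e].$$

**Theorem 3.2 (Expansion).** *For every $A\subseteq\Sigma$ with $|A|\le L$, the functions $\Gamma_j,K_j,\rho_j$ can be chosen so that the following holds. If $J$ is a set of at most $L$ leaf states with labels in $A$, then the XOR of their forms contains at least $2|J|$ variables.*

We prove this in Section 4.

### 3.2 The hard system

Let $k_j=\beta^j$. To a history $h$ and a level $0\le j\le\ell$, assign the node
$$v_j(h)=\big(j,\ a,\ h_{\le(a-1)k_j}\big),\qquad\text{where } a=\lfloor|h|/k_j\rfloor.$$
Call the node *initial* if $a\le1$. An initial node has an empty prefix, so it is determined by $(j,a)$. Level $\ell$ has a single node, which is initial.

The node $v_j(h)$ determines $v_{j+1}(h)$. Indeed, the next index is $a'=\lfloor a/\beta\rfloor$, and $(a'-1)k_{j+1}\le(a-1)k_j$. So these nodes form a tree.

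Name a node by $a\bmod\beta$ together with the updates that its prefix adds to its parent's prefix. There are fewer than $2k_{j+1}$ such updates, and siblings get different names. We may therefore take $b_j=3k_{j+1}\le3n^2$. Then
$$s_j/k_j=36d\ell^2\beta^2\qquad(j<\ell).\tag{1}$$

Enlarge $\mathcal Q$ to $\mathcal Q^+$ by adding auxiliary queries $(\mathsf{key},j,e)$ and $(\mathsf{pad},j,e)$ for $j<\ell$ and $e\in[s_j]$. Identify $A=(\mathcal U\cup\{\bot\})\times\mathcal Q^+$ with a subset of $\Sigma$. Its size is at most $(n+1)(n+2\ell\sqrt L)\le L$. Fix the functions given by Theorem 3.2.

For $q\in\mathcal Q^+$, write $F(h,q)$ for the form of the leaf state $(v_0(h),(u,q))$. Here $u$ is the last update of $h$, or $\bot$ if $h$ is empty. Different pairs $(h,q)$ give different leaf states.

Regard answers as symbols. The system has an equation
$$F(h,q)=f(h,q)\tag{2}$$
for every history $h$ and every $q\in\mathcal Q$. For every non-initial node $v=(j,a,g)$ and every $e\in[s_j]$, it also has the equations
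$$F\big(g,(\mathsf{key},j,e)\big)=K_j(y(v),e),\tag{3}$$
$$F\big(g,(\mathsf{pad},j,e)\big)\oplus P[v,e]=0.\tag{4}$$
Each of these stands for $W$ equations over $\mathbb F_2$, one per bit position.

**Claim 3.3.** *There is a pseudo-expectation $\widetilde{\mathbb E}_0$ of degree $L/2$ on the pad bits that gives value $0$ to the violation indicator of every bit equation in (2)–(4).*

*Proof.* A non-initial node is determined by $j$ and $g$, so different equations use different pairs $(h,q)$. By Theorem 3.2, the forms $F$ in any $x\le L$ equations sum to a form with at least $2x$ variables. The extra terms in (4) cancel at most $x$ of them.

Different bit positions use disjoint variables. Hence any $x\le L$ bit equations also sum to a form with at least $x$ variables. Each bit equation has at most $(\ell+1)d+1\le L/2$ variables, so Lemma 2.4 applies. ∎

### 3.3 Simulation theorem

Let $R$ denote the pads of the initial nodes.

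**Theorem 3.4 (Simulation).** *There is a map $R\mapsto\pi(R)$ into programs with times $(t_u,t_q)$ such that:*

*(a) each operation consults at most $n$ symbols of $R$, whatever it reads from memory;*

*(b) for every history $h$ and $q\in\mathcal Q$, there is a set $\mathcal E_{h,q}$ of at most $n^2+1$ of the equations (2)–(4) such that $\mathrm{Err}_{h,q}(\pi(R))=0$ for every assignment to the pads that satisfies $\mathcal E_{h,q}$.*

*Proof.* The program has $R$ and the functions $\Gamma_j,K_j,\rho_j$ built in. In particular, it knows the pads and keys of the initial nodes.

Memory holds the current length $T$ of the history and the list of updates. For each $j<\ell$ and $2\le a\le n/k_j$, it also holds arrays $\mathrm{Pad}_{j,a}$ and $\mathrm{Key}_{j,a}$ of $s_j$ symbols each. Every array entry is written at most once.

> **Eval$(T',q)$.** Read update number $T'$, using $\bot$ if $T'=0$, and form the initial label $\lambda_0$. For $j=0,\dots,\ell$, do the following.
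> 1. Set $a=\lfloor T'/k_j\rfloor$.
> 2. Fetch the entries $\Gamma_j(\lambda_j)$ of $\mathrm{Pad}_{j,a}$.
> 3. If $j<\ell$, fetch the same entries of $\mathrm{Key}_{j,a}$ and apply $\rho_j$ to obtain $\lambda_{j+1}$.
>
> When $a\le1$, use the built-in values in place of the arrays. Return the XOR of all pad entries fetched.
>
> **Query $q$.** Return Eval$(T,q)$.
>
> **Update.** Increment $T$ and record the update. For each $j<\ell$, let $a=\lceil T/k_j\rceil$ and $c=(a-1)k_j$. If $2\le a\le n/k_j$, take the $(T-c)$-th group of $s_j/k_j$ positions, and for each position $e$ in it set
> $$\mathrm{Key}_{j,a}[e]\leftarrow\mathrm{Eval}(c,(\mathsf{key},j,e)),\qquad\mathrm{Pad}_{j,a}[e]\leftarrow\mathrm{Eval}(c,(\mathsf{pad},j,e)).$$

An operation that reads an invalid counter or update stops with a default result. Idle probes fill any unused time.

*Cost.* One call to Eval takes $O(\ell d\theta)=O(\theta^2\ell^2)$ probes. By (1), an update makes at most $72d\ell^3\beta^2$ calls, so it takes $O(\beta^2\theta^3\ell^6)$ probes. Each call consults at most $(\ell+1)d$ symbols of $R$. For large $C$, this gives the time bounds and (a). The layout uses $O(nt_u)\le2^w$ cells.

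*Correctness.* Let $\mathcal E_{h,q}$ consist of (2) for $(h,q)$, together with (3) and (4) for the nodes
$$v=(j,a,h_{\le(a-1)k_j}),\qquad j<\ell,\quad2\le a\le|h|/k_j.$$
There is at most one such equation per call to Eval, so there are at most $n^2+1$. Suppose that they all hold.

The arrays indexed by $(j,a)$ are completed during update $ak_j$. We show by induction on this time that they equal $P[v,\cdot]$ and $K_j(y(v),\cdot)$.

The calls that fill them have first argument $c=(a-1)k_j$. These calls read only arrays completed by time $c$, which are correct by induction. So each call follows the true trajectory and returns $F(h_{\le c},\cdot)$. Equations (3) and (4) complete the induction step.

The final query likewise returns $F(h,q)$, which is $f(h,q)$ by (2). ∎

### 3.4 The pseudo-data-structure

*Proof of Theorem 3.1.* To find an instruction of $\pi(R)$, replay the operation on the given list of words. By Theorem 3.4(a), this gives each program bit a decision tree of depth at most $nW$ in the pad bits. Since $nW\cdot n^\theta\le L/2$, Fact 2.3(c) shows that
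$$\widetilde{\mathbb E}\,p:=\widetilde{\mathbb E}_0\,p(\pi(R))$$
is a pseudo-expectation of degree $n^\theta$.

Fix $(h,q)$, and let $V$ count the violated bit equations in $\mathcal E_{h,q}$. By Theorem 3.4(b), every assignment to the pads satisfies
$$0\le\mathrm{Err}_{h,q}(\pi(R))\le V.$$
A single decision tree computes both functions. It executes the history and the query, and then reads every variable of $\mathcal E_{h,q}$. Each equation has at most $n$ symbol variables, so the depth is $O(n^3W)\le L/4$. Fact 2.3(a) and Claim 3.3 give
$$0\le\widetilde{\mathbb E}\,\mathrm{Err}_{h,q}\le\widetilde{\mathbb E}_0V=0.\qquad∎$$

## 4 An expansion bound for trees

We now prove Theorem 3.2, using the notation of Section 3.1.

### 4.1 Two random constructions

**Lemma 4.1.** *For each $j\le\ell$, one can choose $\Gamma_j$ so that any $x\le\kappa_j$ distinct labels cover at least $dx/2$ positions exactly once.*

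*Proof.* Split $[s_j]$ into $d$ parts of size $\beta\kappa_j$. Let each label choose an independent uniform position in each part.

Fix $x\le\kappa_j$ labels and expose their $dx$ choices in order. Each choice repeats an earlier one with conditional probability at most $1/\beta$. So the probability of at least $dx/4$ repeats is at most
$$2^{dx}\beta^{-dx/4}\le\beta^{-dx/8}\le(4|\Sigma|)^{-x}.$$
A union bound over all nonempty sets gives total probability less than $1$. Each repeat spoils at most two choices, so at least $dx/2$ choices are unique. ∎

The *loss* of a function $g$ on a finite set $S$ is $|S|-|g(S)|$. The loss on a subset of $S$ is no larger than the loss on $S$.

**Lemma 4.2.** *Consider a family of subsets of a finite set $\Omega$, each of size at most $L^2$ and each with a positive integer weight. Suppose that, for every $B$, at most $L^{2B}$ members have weight $B$. Then some $g:\Omega\to\Sigma$ has loss less than the weight on every member.*

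*Proof.* Choose $g$ uniformly at random. On a fixed member, its loss is at least $B$ with probability at most $(L^2)^B(L^2/|\Sigma|)^B=L^{-3B}$. The union bound is $\sum_{B\ge1}L^{-B}<1$. ∎

### 4.2 Few collisions on small subtrees

For a set $J$ of leaf states, let $N_j(J)$ be the number of distinct level-$j$ states on their trajectories. Let $\mathrm{wt}_j(J)$ be the total weight of the distinct nodes that they visit at levels $0,\dots,j$, where a level-$i$ node has weight $b_i$.

**Lemma 4.3.** *The functions $K_j$ and $\rho_j$ can be chosen so that, for every $j<\ell$ and every set $J$ of at most $L$ leaf states with labels in $A$,*
$$N_j(J)-N_{j+1}(J)\le3\,\mathrm{wt}_j(J).$$

*Proof. Choosing the keys.* Apply Lemma 4.2 to the sets $Y\times[s_j]$ with $Y\subseteq\mathcal Y_j$ and $1\le|Y|\le L$, giving such a set weight $|Y|b_j$. At most $n^B$ of them have weight $B$. Let $K_j$ be the resulting function. We claim that
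$$\mathrm{view}_j\text{ has loss at most }2b_j|Y|\text{ on }Y\times\Sigma.\tag{5}$$

At most $2b_j|Y|$ pairs in $Y\times[s_j]$ share their $K_j$-value with another pair. So for some $y\in Y$, the set $E$ of positions $e$ at which $(y,e)$ shares its value has size at most $2b_j$.

Suppose that $(y,\lambda)$ has the same view as a different pair $(y',\lambda')\in Y\times\Sigma$. Then $\lambda'=\lambda$ and $y'\ne y$, and therefore $\Gamma_j(\lambda)\subseteq E$. At most $2b_j$ labels satisfy this inclusion, because any $2b_j+1\le\kappa_j$ labels cover more than $2b_j$ positions by Lemma 4.1. Deleting $y$ thus lowers the loss by at most $2b_j$. Induction on $|Y|$ proves (5).

*Choosing the hash functions.* Choose $\rho_0,\rho_1,\dots$ in order. A *shape* is a tree with its root at level $j+1$ and between $1$ and $L$ leaves, all at level $0$. Its non-root nodes carry names from the sets $\mathcal Y_i$, and its weight is their total weight.

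A shape of weight $B$ has at most $B$ edges. There are at most $4^B$ ordered trees of this size, and each has at most $n^B$ namings. So there are at most $(4n)^B\le L^{2B}$ shapes of weight $B$.

The level-$j$ view of a trajectory depends only on its initial label and on the names of $v_0,\dots,v_j$. It does not depend on $\rho_j$ or on the rest of the tree. Each shape therefore determines a set of at most $L|A|\le L^2$ possible level-$j$ views. Apply Lemma 4.2 to these sets to obtain $\rho_j$.

*Combining the bounds.* Both sides of the desired inequality are sums over level-$(j+1)$ nodes. We may therefore assume that all trajectories of $J$ pass through one such node.

Siblings have different names, so the level-$j$ states correspond to distinct pairs $(y,\lambda)$. By (5), passing from these pairs to views loses at most $2\,\mathrm{wt}_j(J)$. The visited nodes form a shape of weight $\mathrm{wt}_j(J)$, so applying $\rho_j$ loses at most $\mathrm{wt}_j(J)$ more. ∎

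### 4.3 Proof of the expansion bound

Put a token on each state of $J$, and move the tokens along their trajectories one level at a time. After each move, cancel tokens that occupy the same state in pairs, until at most one remains there. The remaining tokens are *alive* at that level.

Tokens in the same state have the same future. Hence the XOR of the forms in $J$ equals the XOR of the sums $\bigoplus_{e\in\Gamma_j(\lambda)}P[v,e]$, taken over all levels $j$ and all states $(v,\lambda)$ holding a live token.

*Light nodes give surviving variables.* Call a level-$j$ node *light* if at most $\kappa_j$ tokens are alive at it, and *heavy* otherwise. The root is light, since $\kappa_\ell=L$. Mark every token that is ever alive at a light node, and let $\eta$ be the number of marked tokens.

Live tokens at one node have distinct labels, and distinct nodes own distinct variables. By Lemma 4.1, the XOR contains at least $d\eta/2\ge8\eta$ variables. It remains to show that $\eta\ge|J|/4$.

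*Heavy nodes have small weight.* Level $i$ has at most $|J|/\kappa_i$ heavy nodes. The total weight of all heavy nodes is therefore at most
$$\sum_{i<\ell}\frac{b_i|J|}{\kappa_i}=\frac{|J|}{12\ell}.$$

*Counting unmarked tokens.* Every unmarked token is cancelled, because the root is light. At most $\eta$ of them are cancelled against marked tokens.

Fix $j<\ell$, and let $J'\subseteq J$ correspond to the unmarked tokens alive at level $j$. These tokens occupy distinct states and have visited only heavy nodes. By Lemma 4.3, the number of pairs of them cancelled in the next move is at most
$$N_j(J')-N_{j+1}(J')\le\frac{|J|}{4\ell}.$$
Over all $\ell$ moves, at most $|J|/2$ tokens are cancelled in this way. Thus $|J|\le2\eta+|J|/2$, which gives $\eta\ge|J|/4$. ∎

## 5 The Disjointness bound in polynomial degree

In multiphase Disjointness, updates insert elements of $[n]$ first into sets $S_1,\dots,S_n$ and then into a set $X$. Query $q$ asks whether $S_q\cap X=\emptyset$. This problem has size $n^2+n$.

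**Theorem 5.1.** *Let $\gamma=2(t_uw)^2$ and $\ell=\lfloor\log n/(4\log\gamma)\rfloor$. Every pseudo-data-structure of degree $n^3$ for multiphase Disjointness, with $t_u,t_q\ge1$, has $t_q>\ell^2/8$.*

With Fact 2.2, this proves Theorem 1.2. Pătraşcu's reduction [Păt10] replaces each operation by one reachability operation. A reachability program therefore restricts to a Disjointness program, and the same proof applies.

We use Ko's epochs, sample and verification [Ko26a, Ko26b]. In place of his entropy and corruption arguments, we estimate in two ways the probability that several runs produce the same message.

Assume for contradiction that $t_q\le\ell^2/8$. Then $\ell\ge1$, so $t_uw\le n^{1/8}$.

### 5.1 The hard distribution

Let $k_i=\gamma^i\le n^{1/4}$ for $i\in[\ell]$. Take disjoint blocks $B_i\subseteq[n]$, where $B_i$ consists of $k_i$ buckets of size $\lfloor\sqrt n\rfloor$.

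Each $S_q$ contains each element of $B_i$ independently with probability $1/(2\ell k_i)$. Epochs occur in the order $\ell,\dots,1$. Epoch $i$ inserts into $X$ one independent uniform element from each bucket of $B_i$.

The expected size of $S_q\cap X$ is $1/2$. Hence, with probability at least $1/3$, at least $n/4$ of the sets are disjoint from $X$.

A *run* executes the updates and then all $n$ queries. It inspects at most $n^{2.2}$ program bits. Let $C_i$ be the set of cells last written in epoch $i$. Call $q$ *$i$-cheap* if $S_q\cap X=\emptyset$ and $q$ probes at most $\ell/4$ cells of $C_i$. Since $t_q\le\ell^2/8$, each disjoint query is $i$-cheap for at least half of the epochs.

Let $E_i$ indicate that all $n$ answers are correct and at least $n/8$ queries are $i$-cheap. For every program and every history $h$ in the support,
$$\sum_iE_i+\sum_q\mathrm{Err}_{h,q}\ge\mathbf 1[\text{at least }n/4\text{ sets are disjoint from }X].$$
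By Fact 2.3(a), some epoch $i$ has $\mathbb E\,\widetilde{\mathbb E}\,E_i\ge1/(3\ell)$, where $\mathbb E$ averages over the input. Fix this $i$ and put $k=k_i$.

### 5.2 Many runs share a message

Consider a run with $E_i=1$. We have $|C_i|\le kt_u$ and $k/w\ge\ell$. Sample $k/w$ cells of $C_i$ uniformly, or take all of $C_i$ if it is smaller. The sample contains any given set of at most $\ell/4$ cells of $C_i$ with probability at least
$$(2t_uw)^{-\ell/4}\ge n^{-1/16}.$$
So some sample contains all the $C_i$-probes of at least $\mu=n^{14/15}$ cheap queries. Let $\widetilde C$ be the lexicographically first such sample.

The *message* $\Phi$ lists the addresses and final contents of $\widetilde C$ and of all cells written after epoch $i$. There are at most $2t_uk/\gamma\le k/w$ cells of the second kind. So $\Phi$ takes at most $2^{5k}$ values.

Write the input as $(\omega,x)$, where $x=X\cap B_i$ and $\omega$ is the rest. Let $G_{\omega,x,\phi}$ indicate that $E_i=1$ and $\Phi=\phi$. Let $r$ be a power of two in $[n^{1/8},2n^{1/8})$, and let $x_1,\dots,x_r$ be independent copies of $x$. Define
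$$H=\sum_\phi\prod_{a=1}^rG_{\omega,x_a,\phi}.$$
For fixed inputs, $H$ is Boolean and has a decision tree of depth $rn^{2.2}\le n^3/2$. Fact 2.3(b), followed by ordinary convexity, gives
$$\mathbb E\,\widetilde{\mathbb E}\,H\ge\mathbb E_\omega\sum_\phi\big(\widetilde{\mathbb E}\,\mathbb E_xG_{\omega,x,\phi}\big)^r\ge(3\ell)^{-r}2^{-5kr}\ge2^{-6kr}.\tag{6}$$

### 5.3 The contradiction

A *certificate* consists of:

- for each $q\in[n]$, a list $T_q$ of $t_q$ addresses, or the symbol $\bot$;
- for each $a\in[r]$, a set $U_a$ of at most $kt_u$ addresses.

It *accepts* $(q,a)$ if $T_q\ne\bot$ and $T_q$ avoids $U_a$. It is *valid* if every $a$ lies in at least $\mu$ accepted pairs, and every accepted pair has $S_q\cap x_a=\emptyset$.

**Claim 5.2.** *If $H(\pi)=1$ for some program $\pi$, then the inputs have a valid certificate.*

*Proof.* All $r$ runs have the same memory before epoch $i$. Overwrite this memory with their common message to obtain $M^*$. Run each query $q$ on $M^*$. Let $T_q$ be its list of probes if it answers "disjoint", and $\bot$ otherwise.

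Let $U_a$ be the set $C_i\setminus\widetilde C$ of run $a$. The final memory of that run agrees with $M^*$ outside $U_a$. If $(q,a)$ is accepted, then query $q$ also answers "disjoint" in run $a$. This answer is correct because $E_i=1$.

Conversely, at least $\mu$ cheap queries of run $a$ avoid $U_a$. They execute identically on $M^*$, so they are accepted. ∎

We now bound the probability that a valid certificate exists. Call $x_a$ *fresh* if at least $k/2$ of its elements lie in none of $x_1,\dots,x_{a-1}$.

*Few fresh sets.* If fewer than $r/2$ sets are fresh, then at least $rk/4$ of the $rk$ bucket choices repeat an earlier choice. Each repeats with conditional probability at most $n^{-1/4}$. This event has probability at most $2^{rk}n^{-rk/16}\le2^{-8rk}$.

*Many fresh sets.* Fix $x_1,\dots,x_r$ with at least $r/2$ fresh sets, and fix a certificate. Its validity requires at least $r\mu k/4$ specified memberships of elements of $B_i$ in the sets $S_q$ to fail. These memberships are distinct and independent. So the certificate is valid with probability at most
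$$\exp\big(-r\mu/(8\ell)\big)\le\exp(-n^{1.05}).$$
There are at most $2^{2w(nt_q+rkt_u)}=2^{O(n\log^3n)}$ certificates. Hence some certificate is valid with probability at most $2^{-n}\le2^{-8rk}$.

By Claim 5.2, $H$ is the zero polynomial except with probability $2\cdot2^{-8rk}$ over the inputs. Fact 2.3(a) gives $\widetilde{\mathbb E}\,H\le1$ for all inputs. Therefore $\mathbb E\,\widetilde{\mathbb E}\,H\le2\cdot2^{-8rk}$, which contradicts (6). This proves Theorem 5.1. ∎

## AI methodology

This paper was written by Claude (Anthropic). Its proofs have not been machine-checked.

## A Consequences for other models

### A.1 The multiphase game

In Pătraşcu's game, Alice holds $(S_1,\dots,S_m,q)$ and Bob holds $(X,q)$, where all sets lie in $[n]$. Merlin sees the sets but not $q$, and sends advice to Bob. Alice and Bob then communicate to decide whether $S_q\cap X=\emptyset$.

The variables are now the bits of the players' strategy tables. There is one error polynomial per input, and proofs are defined as in Definition 2.1.

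**Corollary A.1.** *Let $m=n^{O(1)}$ and fix $0<\delta<1$. Every SoS proof ruling out protocols with $n^{1+\delta}$ bits of advice and $n^\delta$ bits of communication has degree $2^{n^{\Omega(1)}}$.*

*Proof.* Theorem 3.1 gives a pseudo-data-structure of degree $2^{n^{\Omega(1)}}$ for Disjointness with $t_u=t_q=\lfloor n^{\delta/2}\rfloor$.

Apply the simulation of [Păt10]. Merlin sends the cells written while $X$ is inserted. Alice runs the query and asks Bob about each address. She uses her own copy of a cell when Bob has no newer one. This takes $O(nt_uw)$ bits of advice and $O(t_qw)$ bits of communication.

Each strategy bit has a decision tree of depth $n^{O(1)}$ in the program, and the protocol errs only when the program does. Fact 2.3(a) and (c) give a pseudo-expectation of degree $2^{n^{\Omega(1)}}$ on protocols under which every error polynomial vanishes. As in Fact 2.2, this excludes a proof of that degree. ∎

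### A.2 Static data structures

A static problem is a function $f:[n]^k\times\mathcal Q\to[n]$ with $k,|\mathcal Q|\le n$. The variables are the bits of the query program and, for each input, the bits of its $s$ memory cells.

**Corollary A.2.** *For every constant $c$ and every $k\log^2n\le s\le n$, every static problem has a pseudo-data-structure of degree $n^c$ with space $s$ and query time $O(\log n/\log(s/k))$.*

*Proof.* Take $\theta=\lceil c\rceil$ and $\beta=\lfloor(s/k)^{1/3}\rfloor$. Apply Theorem 3.2 to the tree of height $\ell=1$ whose leaves are the inputs. Each input is its own name, $b_0=k$, and $A=\mathcal Q$. Lemma 2.4 then applies to the equations $F(x,q)=f(x,q)$.

Let the memory for $x$ hold its pad and its key, and build the root's pad into the program. The memory uses $O(d\beta k)\le s$ cells. A query evaluates $F(x,q)$ with $O(d)=O(\log n/\log(s/k))$ probes.

Every memory bit and program bit has a decision tree of depth $O(dW)$ in the pad bits. An incorrect answer implies a violation of the corresponding equation. Fact 2.3(a) and (c) finish the proof as in Section 3.4. ∎
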